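\documentclass[11pt]{article}
\usepackage{amssymb,amsmath,amsthm}
\newtheorem{Th}{Theorem}
\newtheorem{Le}{Lemma}
\newtheorem{Prop}{Proposition}
\renewcommand{\le}{\leqslant}\renewcommand{\ge}{\geqslant}
\newcommand{\R}{\mathbb R}\newcommand{\Z}{\mathbb Z}
\newcommand{\PP}{\mathsf P}\newcommand{\EE}{\mathsf E}
\newcommand{\one}{\mathbf 1}\newcommand{\nn}{\mathbf n}
\newcommand{\cA}{\mathcal A}\newcommand{\cB}{\mathcal B}
\newcommand{\cC}{\mathcal C}\newcommand{\cI}{\mathcal I}
\newcommand{\cN}{\mathcal N}\newcommand{\cR}{\mathcal R}
\newcommand{\cT}{\mathcal T}\newcommand{\cZ}{\mathcal Z}
\newcommand{\He}{\mathrm{He}}

\title{Limiting Distribution of Frobenius Numbers for Large $n$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\section{Introduction}

In this paper we find the shape of the limiting distribution of Frobenius numbers when the number of arguments is large. After centering and rescaling, it converges to the Gumbel law $\exp(-e^{-x})$. Let us first fix the setting and recall what is known.

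Let $Q_N$ be the set of integer vectors $a\in[1,N]^n$ whose coordinates have greatest common divisor $1$, and let $P_N$ be the uniform measure on $Q_N$. The Frobenius number $F(a)$ is the largest integer outside $a_1\Z_{\ge0}+\dots+a_n\Z_{\ge0}$. Put
$$d=n-1,\qquad f(a)=F(a)/(a_1\cdots a_n)^{1/d}.$$
For $n=2$ there is Sylvester's formula. For $n=3$ a limit law was obtained in \cite{BS,SSU}, and Ustinov \cite{U} computed its density. For general $n$, let $L$ be a Haar-random lattice of covolume one in $\R^d$. Let $\theta_n$ be the least volume of a dilate of the standard simplex whose translates by $L$ cover $\R^d$. Marklof \cite{M} proved the following theorem.

\begin{Th}\label{marklof}
For $n\ge3$ and $N\to\infty$, the law of $f(a)$ converges to the law of $(d!\,\theta_n)^{1/d}$, and the latter has no atoms.
\end{Th}

No closed formula for this law is known for any $n\ge4$. Str\"ombergsson \cite{S} showed that $\theta_n\le1.757^d$ with probability tending to one as $n\to\infty$, and asked whether $\theta_n^{1/d}\to1$. This follows from the work of Ordentlich, Regev and Weiss \cite{ORW1}, which gives $\theta_n=O(n^2)$ in probability. Recently, after the progress in \cite{LL}, it was shown in \cite{OA} that every convex body has \emph{some} lattice covering of density $O(d\log d)$. These results are upper bounds, and they do not describe the fluctuations of $\theta_n$. We shall use a second theorem of Ordentlich, Regev and Weiss \cite[Theorem 1.1]{ORW2}.

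\begin{Th}\label{orw}
Let $d>25$ and $0<\epsilon,\delta<1$, and let $B$ be a convex body of volume $|B|\ge2^{66}(\epsilon\delta)^{-6.5}d^3$. With probability greater than $1-\delta$, every translate of $B$ contains between $(1-\epsilon)|B|$ and $(1+\epsilon)|B|$ points of $L$.
\end{Th}

Our centering constant comes from a Poisson model. For $y\in\R^n$ write $\Sigma y=y_1+\dots+y_n$, and put
$$H=\{\Sigma z=n\},\quad H_0=\{\Sigma z=0\},\quad K(y)=\{z\in H:\ z_l+y_l>0\text{ for all }l\}.$$
Let $V>n$ be the root of $V=n\log V+n$. Normalize the volume on $H$ and $H_0$ by $|K(0)|=V$. Then
$$|K(y)|=V(1+\Sigma y/n)_+^d,\qquad K(y)\cap K(y')=K(y\wedge y').$$
We call $y$ a \emph{hole} of a set $\Lambda\subset H$ if $K(y)\cap\Lambda=\emptyset$, and we call $h(y)=V\Sigma y$ its \emph{height}. If $L\subset H_0$ is a Haar-random lattice of covolume one and $\one=(1,\dots,1)$, then $\theta_n$ is the largest value of $|K(y)|$ over the holes of $L+\one$.

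Holes come in large clusters, and we count each cluster by its highest point on a grid. Put
$$\varepsilon=\frac1{n^3V},\qquad\Gamma=\varepsilon\Z^n,\qquad w=\frac{\lceil32\log n\rceil}V,\qquad\ell=(\log n)^{-1/2}.$$
Order $\R^n$ first by height and then lexicographically, and denote this order by $\succ$. A \emph{competitor} is a vector $s\in\Gamma$ with $s\succ0$, $|s|_\infty\le w$ and $|s|_1\le\ell$. A hole $y$ is a \emph{top} if $y+s$ is not a hole for any competitor $s$. Let $\tau(h)$ be the probability that a given point of height $h$ is a top of a Poisson process of intensity one on $H$. Let $\varrho=Vd!\,n^{-d}\varepsilon^d$ be the covolume of $\Gamma\cap H_0$.

\begin{Th}\label{poisson}
We have $\tau(0)=\varrho\,e^{O(n/\log n)}$, and $(\log\tau)'(h)=-1+O(1/\log n)$ for $|h|\le n$.
\end{Th}

So the equation $n^3\tau(h_n)=\varrho$ has a unique root in $[-n,n]$, and $h_n=O(n/\log n)$. Define
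$$b_n=V\Bigl(1+\frac{h_n}{nV}\Bigr)^d=n\log n+n\log\log n+n+O\Bigl(\frac{n\log\log n}{\log n}\Bigr).$$
Our main result is as follows.

\begin{Th}\label{main}
For every real $x$,
$$\lim_{n\to\infty}\PP\{\theta_n\le b_n+x\}=\exp(-e^{-x}).$$
Consequently, with $\alpha_n=(d!\,b_n)^{1/d}$,
$$\lim_{n\to\infty}\ \lim_{N\to\infty}P_N\Bigl\{f(a)\le\alpha_n+\frac x{e\,n\log n}\Bigr\}=\exp(-e^{-x}).$$
\end{Th}

For coverings by independent translates in a fixed dimension, a Gumbel law was proved by Janson \cite{J}. Poisson approximations for random lattices go back to Rogers \cite{R}, and they reach sets whose volume is a small multiple of the dimension \cite{Kim,K2}. Our simplices have volume about $n\log n$ and are empty with probability about $n^{-n}$, so we need a Poisson approximation with a small \emph{relative} error. We obtain it by applying a small Gaussian shear to the lattice. The idea of using the $n^2$ parameters of a linear map to move more than $n$ lattice points appears in Klartag's work on packings \cite{K1}.

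Section~\ref{s2} deduces Theorem~\ref{main} from two propositions about lattices. Theorem~\ref{poisson} is proved in Section~\ref{s3}, and the propositions in Section~\ref{s4}. Throughout, $n$ is large, $k$ is a fixed positive integer, and $C,\kappa$ are positive constants depending at most on $k$. All estimates are uniform in the remaining data.

\section{The limiting distribution of $\theta_n$}\label{s2}

Put
$$T=\lceil\log n\rceil^{12},\quad D=T^4,\quad\Delta=\frac{\lceil VT^3/n\rceil}V,\quad\sigma=\frac\Delta{T^2},\quad h_+=\lfloor n\ell\rfloor,\quad\nu=\lfloor n/4\rfloor.$$
Thus $w\sim32/n$, $\sigma\sim T/n$ and $\Delta\sim T^3/n$. For $i\le\nu$, the \emph{row} $i$ is the pair of coordinates $\{2i-1,2i\}$, and $f_i=e_{2i-1}-e_{2i}$. Let $G_1,\dots,G_\nu$ be independent standard Gaussian vectors in $\R^{n-2\nu}$, independent of $L$. For $z\in\R^n$ put
$$u(z)=\frac{(z_l-1)_{l>2\nu}}{\sqrt{n-2\nu}},\qquad X_i(z)=\langle G_i,u(z)\rangle,\qquad g(z)=z+\sigma\sum_iX_i(z)f_i.$$
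The affine map $g$ preserves $H$, the volume and $u$. Let $L_0$ be the preimage of $L$ under its linear part. Take independent uniform points $t^1,\dots,t^k$ of $H_0/L$, and put $\Lambda^j=L+\one+t^j$. We call the tuple $\Lambda_0^j=g^{-1}\Lambda^j$, $j\le k$, the \emph{base}. It has the same law as $(\Lambda^j)$ and is independent of $G$.

A point $y$ is \emph{admissible} for $\Lambda$ if $\max|G_{il}|\le n^{1/4}$, and if
$$|X(z)|_\infty\le T^2(1+|u(z)|)/10$$
for every $z\in\Lambda+y$ of one of the following two kinds:
\begin{itemize}
\item $\min_lz_l>-20\Delta$;
\item $|u(z)|\le3$ and $\min_l(g^{-1}z)_l>-20\Delta$.
\end{itemize}
A \emph{peak} is an admissible top $y$ with $h(y)\in n^{-3}\Z\cap[-h_+,h_+]$ for which there is no admissible hole $y'\in y+\Gamma$ with $y'\succ y$, $h(y')\le h_+$ and $|y'-y|_1\le2D$. Both notions depend only on $\Lambda+y$ and $G$. Below, ``dist'' is the $\ell_1$-distance.

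In Section~\ref{s4} we define \emph{flat} lattices and prove the next three statements.

\begin{Le}\label{flat}
The lattice $L$ is flat with probability $1-o(1)$. A flat lattice has no nonzero vector shorter than $\sqrt n/2$. If $\Lambda$ is a fixed translate of a flat lattice and $|\Sigma y|\le1$, then $y$ is admissible with probability $1-o(1)$.
\end{Le}

\begin{Prop}\label{void}
For each $j\le k$ fix one or two \emph{centers} $c\in\Gamma$ with $|c|_1\le5D$ and $|\Sigma c|\le1$. Let $W^j$ be the union of the corresponding simplices $K(c)$. Let $\mathcal S$ be the event that
\begin{itemize}
\item[(i)] $L_0$ is flat;
\item[(ii)] each center of $\Lambda^j$ is within $\ell_\infty$-distance $3w$ of a point admissible for $\Lambda^j$;
\item[(iii)] ${\rm dist}(\Lambda^i+c,\Lambda^j+c')\ge D/2$ for all $i\ne j$ and all their centers $c,c'$.
\end{itemize}
Then, for every event $\cB$ determined by the base,
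$$\PP\{\mathcal S,\ \cB,\ \Lambda^j\cap W^j=\emptyset\text{ for all }j\}\le2\,\PP(\cB)\,e^{-\sum|W^j|}+e^{-n\log^2n}.$$
\end{Prop}

\begin{Prop}\label{peaks}
Let $y^1,\dots,y^k$ have heights $h^1,\dots,h^k\in n^{-3}\Z\cap[-h_+,h_+]$. The probability that $L_0$ is flat, each $y^j$ is a peak of $\Lambda^j$, and ${\rm dist}(\Lambda^i+y^i,\Lambda^j+y^j)>D$ for $i\neq j$, equals $(1+o(1))\prod_j\tau(h^j)$.
\end{Prop}

Put $y_0=-\one/V$, a point of height $-n$. Let $\mathcal G$ be the set of $c\in V^{-1}\Z^n$ with $-2n\le h(c)\le h_+$ and $\ell/2\le|c-y_0|_1\le4D$. If $|c-y_0|_1=\rho$, then $\Sigma(c\wedge y_0)\le-\rho/2$, and so
$$|K(c)\cup K(y_0)|\ge2V-3n-Ve^{-\rho/3}.$$
There are at most $(CV\rho/n)^n$ such $c$, and $V\rho/n\ge\frac12\sqrt{\log n}$. Summing separately over $\rho\le1$ and $\rho>1$ gives
\begin{equation}\label{far}
\sum_{c\in\mathcal G}e^{-|K(c)\cup K(y_0)|}\le e^{-V-n},\qquad\#\mathcal G\le e^{Cn\log\log n}.
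\end{equation}

\begin{Le}\label{clusters}
With probability $1-o(1)$, all holes of $L+\one$ have height less than $h_+$, and no two holes of height at least $-h_+$ are at distance between $1$ and $3D$.
\end{Le}

\begin{proof}
We may assume that $L$ and $L_0$ are flat. Suppose that $y$ is a hole of height $h_+$, chosen as a function of $L$. The points $y-s$ with $s\ge0$ and $h(s)=n$ are holes. They are distinct modulo $L$ and fill a set of volume $V^{1-d}\ge e^{n-V}$. By Lemma~\ref{flat}, with probability $1-o(1)$ at least half of them are admissible. On the other hand, by Proposition~\ref{void} with $k=1$, the admissible holes of height $h_+-n$ have expected volume at most $3e^{n-V-h_+/2}$ modulo $L$. Markov's inequality gives the first assertion.

Now suppose that $y,y'$ are holes with heights in $[-h_+,h_+]$, at distance between $1$ and $3D$. For $s\ge0$ with $h(s)=n+h(y)$, translate $L+\one$ by $y-s-y_0\in H_0$. The translate has the holes $y_0$ and $y'-y+s+y_0$. Rounding the second one down gives a hole $c\in\mathcal G$. These translations fill a set of volume $e^{n-V-o(n)}$, and with probability $1-o(1)$ both $y_0$ and $c$ are admissible for at least half of them. By Proposition~\ref{void} and \eqref{far}, the expected volume of all such translations is at most $3e^{-V-n}$. We conclude by Markov's inequality again.
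\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
Fix $x$ and put $h_*=h_n+x$. On each level $\{h(y)=h\}/L$ with $h\in n^{-3}\Z\cap[h_*,h_+]$, take the volume divided by $\varrho$. Let $\mathfrak m$ be the restriction of the sum of these measures to the peaks of $L+\one$. Set $\mathfrak m=0$ if $L_0$ is not flat.

The mass of a small set is the average, over the translates of $\Gamma$ by $H_0$, of the number of peaks of that grid in the set. Two peaks on one grid are more than $2D$ apart. Hence every ball of radius $D$ has mass at most $1$.

Let $Z_k$ be the $\mathfrak m^{\otimes k}$-measure of the tuples whose mutual distances modulo $L$ exceed $D$. By Proposition~\ref{peaks} and Theorem~\ref{poisson},
$$\EE Z_k=(1+o(1))\Bigl(\varrho^{-1}\sum_h\tau(h)\Bigr)^k\longrightarrow e^{-kx}.$$
We have $Z_1Z_k\le Z_{k+1}+kZ_k$, so all moments of $Z_1$ are bounded. Since $Z_k\le Z_1^k$, each $Z_k$ is uniformly integrable. We may therefore restrict to the event of Lemma~\ref{clusters}, with $L$ and $L_0$ flat.

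On this event the holes of height at least $h_*$ form finitely many clusters modulo $L$. Each has diameter at most $1$, and they are more than $3D$ apart. Let $p_1,p_2,\ldots\in[0,1]$ be their masses. Then $Z_k/k!$ is the $k$-th elementary symmetric function of the $p_i$. The Bonferroni inequalities give
$$\EE\prod_i(1-p_i)\longrightarrow\exp(-e^{-x}).$$
Let $h_{\max}$ be the largest height of a hole. If $h_{\max}<h_*$, the product equals $1$. If $h_{\max}\ge h_*+n^{-2}$, every grid meets the cluster of a highest hole. The $\succ$-largest grid point of this cluster is then a top, and it is a peak if it is admissible. It does not depend on $G$, so by Lemma~\ref{flat} this cluster has mass $1-o(1)$ in probability. Therefore
$$\limsup\PP\{h_{\max}<h_n+x\}\le\exp(-e^{-x})\le\liminf\PP\{h_{\max}<h_n+x+n^{-2}\}.$$
Thus $h_{\max}-h_n$ converges to the Gumbel law. Finally,
$$\theta_n=V\Bigl(1+\frac{h_{\max}}{nV}\Bigr)^d=b_n+h_{\max}-h_n+o(1)$$
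in probability. The second assertion follows from Theorem~\ref{marklof}, because $\alpha_n/(d\,b_n)\sim1/(e\,n\log n)$.
\end{proof}

\section{Statistical properties of Poisson holes}\label{s3}

Let $\Pi$ be the Poisson process, $\pi$ its law, and $\cN(B)$ the number of its points in $B$. We use the Mecke formula and the Harris inequality \cite{LP}. Fix $y$ with $|h(y)|\le n$, and describe a point $z$ by the coordinates $x=z+y$. Note that $|K(y)|$ has derivative $1+O(|\Sigma y|+1/n)$ with respect to the height when $|\Sigma y|\le1$.

Given a set of competitors, let $\cI$ be the event that $y$ is a hole and that $y+s$ is not a hole for any $s$ in the set. For $J\subset\{1,\dots,n\}$ and $t\in[0,\infty)^J$, let $\cI_t$ be the same event with only those $s$ retained for which $Vs_i\le t_i$ for all $i\in J$.

\begin{Le}\label{block}
We have $\int_{[0,1]^J}\pi(\cI_t)\,dt\le C^{|J|}\pi(\cI)$ and $\pi(\cI_0)\le n^{4|J|}\pi(\cI)$.
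\end{Le}

\begin{proof}
The sets $B_i=\{-1/V<x_i\le0,\ x_l>w\text{ for }l\ne i\}$ are disjoint. On $B_i$ the \emph{depth} $t_i=-Vx_i$ has density between $1/C$ and $2$ with respect to volume. A point of $B_i$ lies in $K(y+s)$ exactly when $Vs_i>t_i$. So the Mecke formula bounds the integral by $C^{|J|}\EE[1_\cI\prod_{i\in J}\cN(B_i)]$. The event $\cI$ depends on $\Pi\cap B_i$ only through the point of least depth, so this expectation is at most $3^{|J|}\pi(\cI)$. For the second assertion, note that $\cI_t=\cI_0$ when all $t_i<n^{-3}$.
\end{proof}

Suppose that $y$ and $y+s$ are holes. We define a graph on the support of $s$. Each point of $\Pi\cap K(y+s\vee0)$ contributes one edge $ij$, where $i$ is the least index with $x_i\le0$ and $j$ is the least index with $x_j\le-s_j$. Necessarily $s_i>0>s_j$.

If $s'$ is the restriction of $s$ to a union of components, then $y+s'$ is a hole. Indeed, a point of $K(y+s')$ would have its $i$ in that union. Its $j$ would then be in the union too, which is impossible.

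\begin{Le}\label{trees}
Condition on $\cI$, and consider holes $y+s$ with $|s|_1\le2\ell$.
\begin{itemize}
\item[(a)] The probability that one of them has $h(s)\ge0$ and a connected graph on a given set of $j\ge2$ vertices is at most $p_j=C^j(j-2)!\,V^{1-j}$.
\item[(b)] The probability that one of them has $h(s)\ge-Z$, $V|s|_1\ge U$, and a graph all of whose components meet a given set $B$, is at most $C^{|B|}e^{Z/4-U/8}$.
\end{itemize}
\end{Le}

\begin{proof}
Fix the support $S$, its positive part $S_+$, the integers $r_i=\lceil V|s_i|\rceil$, and a spanning forest of the graph. Let $|r|=\sum r_i$. Rounding $s$ down shows that a fixed region outside $K(y)$, of volume at least $\frac12\sum_{S_+}(r_i-1)$, is empty. The edges of the forest come from distinct points. The point of the edge $ij$ lies in a fixed region in which the depth $-Vx_i\in[0,r_i]$ has density at most $2r_j/V$.

Apply the Mecke formula to these points. If $\cI$ holds after they are inserted, then $\cI_t$ holds without them, where $t_i$ is the least depth of an edge point at $i$. Given that $y$ is a hole, $\cI_t$ is increasing, so by the Harris inequality the empty region contributes a factor at most $\exp(-\frac12\sum_{S_+}(r_i-1))$. Since $\pi(\cI_t)$ decreases in $t$, Lemma~\ref{block} bounds the integral of $\pi(\cI_t)$ over all depths by
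$$\pi(\cI)\prod C\deg(i)\,r_i^{\deg(i)},$$
where the product is over the non-isolated $i\in S_+$. If $h(s)\ge-Z$, then $2\sum_{S_+}r_i\ge|r|-|S|-Z$. The conditional probability of the fixed data is therefore at most
$$C^{|S|}e^{Z/4-|r|/4}\prod_{\text{edges }ij}\frac{r_ir_j}V.$$
By Cayley's formula, the sum of $\prod r_ir_{i'}$ over the trees on $j\ge2$ given vertices is $|r|^{j-2}\prod r_i$. Also $|r|^{j-2}\le16^j(j-2)!\,e^{|r|/16}$. Summing over $r$ and the signs gives $p_j$, even with $e^{-|r|/8}$ in place of $e^{-|r|/4}$. This proves (a). For (b), use the spare factor $e^{-|r|/8}\le e^{-U/8}$ and the bound $\sum_j\binom{n-1}{j-1}p_j=O(1)$ for the trees through each point of $B$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{poisson}]
Let $\cI^1$ be the event that $y$ is a hole and that each of the $n$ disjoint slabs $K(y+\varepsilon e_i)\setminus K(y)$ is occupied. It excludes exactly the competitors with one nonzero coordinate. Exclude the other competitors support by support, in order of size. Suppose that the smaller supports have been excluded and that $y+s$ is a hole. Then the graph of $s$ is connected, since otherwise one of its components would be a competitor. By Lemma~\ref{trees}(a),
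\begin{equation}\label{top}
1\ge\frac{\tau(h)}{\pi(\cI^1)}\ge\prod_{j\ge2}(1-p_j)^{\binom nj}\ge e^{-Cn^2/V}.
\end{equation}
At height $0$ we have $\pi(\cI^1)=n^{-3n}e^{-V+O(1)}$. Stirling's formula and the equation for $V$ give $\varrho=n^{-3n}e^{-V+O(\log n)}$. This proves the first assertion.

The \emph{type} $\phi$ of a point of $K(y+w\one)\setminus K(y)$ is the list of its coordinates $x_l\le w$, together with the intervals $(i\varepsilon,(i+1)\varepsilon]$ that contain them. Given that $y$ is a hole, the numbers $\cN_\phi$ of points of each type determine whether it is a top. The volume $\mu_\phi$ of a type with $j$ listed coordinates is an integral of $(n+h/V+O(1))^{d-j}$ over a fixed box. Hence $|\mu_\phi'/\mu_\phi|\le2/V$, and
$$(\log\tau)'=-\frac{d|K(y)|}{dh}+\EE[\,S\mid y\text{ is a top}\,],\qquad S=\sum_\phi\frac{\mu_\phi'}{\mu_\phi}(\cN_\phi-\mu_\phi).$$
Since $\sum\mu_\phi=O(V)$, Bernstein's inequality gives $\pi\{|S|>t\}\le2e^{-\kappa V\min(t,t^2)}$. Conditioning on $\cI^1$ can be realized by changing at most $n$ of these points, which changes $S$ by $O(n/V)$. By \eqref{top}, the remaining conditioning has probability at least $e^{-Cn^2/V}$. So the conditional mean of $S$ is $O(n/V)$.
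\end{proof}

We also need a relaxed form of the event that $y$ is a top. Let $|y|_\infty\le w$ and $|h(y)|\le h_+$. Let $O$ be a set of at most $n/T^{15}$ rows. We also write $O$ for the set of their coordinates, and $e_O$ for its indicator vector. Put $y^\pm=y\pm2\Delta e_O$. Let $[s]$ denote $s$ rounded towards zero to $w\Z^n$. For $v\in w\Z^n$ with $|v|_1\le\ell$, let $\cT(y,v,O,J)$ be the following event:
\begin{itemize}
\item[(T1)] $y^-$ is a hole;
\item[(T2)] for each competitor $s$ that is nonpositive on $J\cup O$, the set $K(y^++s^\circ)\setminus K(y^+)$ is occupied, where $s^\circ$ is $s$ with its coordinates in $O$ set to zero;
\item[(T3)] $y^-+s$ is a hole for some $s\in\Gamma$ with $h(s)\ge0$, $|s|_1\le\ell$ and $[s]=v$.
\end{itemize}
With the centers $c\in\{0,v\}$, put
\begin{equation}\label{zone}
\begin{gathered}
W=\bigcup_cK(c+2w\one+2\Delta e_O),\\
\cZ_O=\bigcup_c\bigl(K(c+7\Delta\one)\setminus K(c+7\Delta\one-14\Delta e_O)\bigr).
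\end{gathered}
\end{equation}
Finally put $M=2\lceil n\log^3n\rceil$.

\begin{Le}\label{relax}
There are weights with $\omega(0)=1$ and $\sum_{v\ne0}\omega(v)=o(1)$ such that
$$\EE\bigl[5^{\cN(W\cap\cZ_O)};\cT(y,v,O,J)\bigr]\le n^{5|J|}e^{T^4|O|}\,\omega(v)\,\tau(h(y)).$$
\end{Le}

\begin{proof}
Put $y'=y^++we_O$ and $Z=10V\Delta|O|$, where $|O|$ counts rows. The points required in (T2) lie in $K(y'+s)\setminus K(y')$. Emptying $K(y')$ therefore preserves $\cT$, and costs a factor at most $e^{2Z}$ in probability. After this, the event $\cI_0$ of Lemma~\ref{block} holds at $y'$ for the set $J\cup O$. Moreover, (T3) gives a hole $y'+s'$ with $h(s')\ge-Z$.

Let $B={\rm supp}\,v\cup J\cup O$. A component of the graph of $s'$ that misses $B$ has nonpositive height, by $\cI_0$. Delete such components, recompute the graph, and repeat. We reach a hole as in Lemma~\ref{trees}(b), with $U=V|v|_1-Z$. Since $\tau$ is decreasing, Lemmas~\ref{block} and~\ref{trees} give
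$$\pi(\cT)\le n^{5|J|}e^{CZ}\omega(v)^2\tau(h(y)),\qquad\omega(v)=\prod_{v_l\ne0}Ce^{-V|v_l|/16}.$$
As $Vw\ge32\log n$, we have $\sum_v\omega(v)\le(1+Cn^{-2})^n$. This settles the case $O=\emptyset$.

In general, (T2) depends only on the types, with respect to the coordinates outside $O$, of the points of $K(y^++w(\one-e_O))\setminus K(y^+)$. Given the number of points of each type, these points lie in $\cZ_O$ independently, each with probability at most $C\Delta|O|$. The rest of $W\cap\cZ_O$ has volume at most $CV\Delta|O|$. Separating off the event $\cN(W)>M$, we get
$$\EE\bigl[25^{\cN(W\cap\cZ_O)};\text{(T1), (T2)}\bigr]\le e^{CM\Delta|O|}\,\pi(\cT(y,0,O,J))+e^{-M}.$$
Now apply the Cauchy--Schwarz inequality, using $M\Delta=o(T^4)$ and $\tau\ge e^{-Cn\log n}$.
\end{proof}

\section{Statistical properties of random lattices}\label{s4}

\subsection{Flat lattices}

Let $\gamma$ denote the standard Gaussian measure in any dimension. For $A\subset H$ and a polynomial $p$, put
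$$\Phi_{A,p}(z)=\int_{[-T^2,T^2]^\nu}p(z,x)\,1_A\Bigl(z+\sigma\sum x_if_i\Bigr)d\gamma(x),\qquad\Phi_A=\Phi_{A,1}.$$
Call $z$ \emph{heavy} for $A$ if $\Phi_A(z)>e^{-T/10}$. Let $K=K(y)$ with $\Sigma y\le100$. For independent Gaussian vectors $x,x'$, the formula for the intersection of two simplices gives
$$\int\Phi_K^2\le|K|\,\EE\exp\Bigl(-\frac{\sigma d}{n+100}|x-x'|_1\Bigr)\le|K|e^{-T/4}.$$
So the heavy points for $K$ form a set of volume at most $e^{-T/25}$. By Pr\'ekopa's theorem $\Phi_K$ is log-concave, so this set is convex.

Put $V_0=e^{T/100}$ and $R=2\lceil\log^2n\rceil$. A lattice is \emph{flat} if it has no nonzero vector shorter than $\sqrt n/2$ and each of its translates $\Lambda\subset H$ has the following two properties.
\begin{itemize}
\item[(F1)] Every $K(y)$ contains at most $4\max(V_0,|K(y)|)$ points of $\Lambda$.
\item[(F2)] Let $\Sigma y\in\varepsilon\Z$, $\Sigma y\le100$ and $|y|_\infty\le n$. At most $2V_0$ points of $\Lambda$ are heavy for $K(y)$. If $\mathcal H$ contains them and has at most $2nV_0$ points, then for every monomial $p$ of degree at most $R$,
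$$\Bigl|\sum_{z\in\Lambda\setminus\mathcal H}\Phi_{K(y),p}(z)-\int\Phi_{K(y),p}\Bigr|\le e^{-\log^5n}.$$
\end{itemize}

\begin{proof}[Proof of Lemma~\ref{flat}]
The ball of radius $\sqrt n/2$ in $H_0$ has volume at most $e^{-\kappa n}$, so Siegel's mean value theorem excludes short vectors. For (F1), apply Theorem~\ref{orw} to the simplices of volume $2^jV_0$, with $\epsilon=1/2$ and $\delta=2^{-j/7}e^{-T/2000}$.

For (F2), expand $p$ in the products $\prod(z_l+y_l+1)^{\alpha_l}\prod(x_i+T^2)^{\beta_i}$. The coefficients have total size $n^{O(R)}$. For such a product, the function $\Phi_{K(y),p}$ is log-concave and at most $(2n)^R\Phi_{K(y)}$. Up to translation there are $n^{O(R)}$ of these functions. Truncate each of them at the value $(2n)^Re^{-T/10}$. This does not affect non-heavy points. It changes the integral by at most $n^{O(R)}e^{-T/25}$, and the points of $\mathcal H$ then contribute no more than this to the sum.

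Consider the heavy sets, the supports of the truncated functions, and their level sets at the levels $(1+e^{-\sqrt T})^j\in[e^{-n},1]$. These are $e^{O(\sqrt T)}$ convex sets. Enlarge those of volume below $V_0$ to volume $V_0$, and apply Theorem~\ref{orw} to all of them with $\epsilon=\delta=e^{-T/2000}$. Summing over the levels gives (F2), with an error $n^{O(R)}e^{-\sqrt T}$.

It remains to check admissibility. By (F1) there are $e^{O(T^3)}$ points of the first kind, and each violates the bound with probability at most $ne^{-T^4/200}$. A violating point of the second kind has $t<|X|_\infty\le2t$ for some $t=2^jT^2/10$. It then lies in a fixed simplex containing $e^{O(tT)}$ points, and each of these has $|X|_\infty>t$ with probability at most $ne^{-t^2/18}$. All these probabilities sum to $o(1)$.
\end{proof}

\subsection{Poisson approximation for a fixed base}

Fix centers as in Proposition~\ref{void}, and a set $O$ of at most $n/T^{15}$ rows. The \emph{window} $W$ is the union of the simplices $K(c+\chi)$, where $\chi=0$ or $\chi=2w\one+2\Delta e_O$. We place different $j$ in disjoint copies of $H$. Define $\cZ_{O'}$ for any set of rows $O'$ as in \eqref{zone}, using all the centers. Let $W_i$ be the window with $\chi+2\Delta e_{\{i\}}$ in place of $\chi$. From now on, ``heavy'' means heavy for a simplex of some $W_i$.

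The window is partitioned into \emph{cells} $A$ with the following properties. Each has volume at least $\mu=e^{-\log^4n}$. Each belongs to the algebra generated by the sets $K(c+s)$ with $s\in\Gamma$ and $|s|_\infty\le3\Delta$. Each indicator $1_A$ is a linear combination of indicators of simplices $K(y)$, $y\in\Gamma$, contained in simplices of $W$, with coefficients of total size $e^{O(\log^3n)}$.

Put $\eta=n^{-1/10}$, $\zeta(z)=(z-\one)/\sqrt n$ and $K^+(c)=K(c+6\Delta\one)$. A point $z$ is \emph{ordinary} if
\begin{itemize}
\item $|u(z)|$ and $|\zeta(z)|$ are within $\eta$ of $1$;
\item at least $n/100$ of its coordinates exceed $3$;
\item whenever $z\in K^+(c)$, at most $T^4/2$ coordinates have $z_l+c_l\le6\Delta$.
\end{itemize}
A \emph{candidate} $a$ is an ordinary point $z_a$ of the base lying in some $K^+(c)$. We write $u_a=u(z_a)$. Let $I_a$ be the set of rows containing a coordinate with $z_l+c_l\le6\Delta$ for such a center, so that $|I_a|\le T^4$. Two candidates form a \emph{bad pair} if $|\langle u_a,u_b\rangle|>\eta$.

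A set $\cC$ of $e^{O(T^3)}$ candidates is \emph{regular} if the following hold.
\begin{itemize}
\item[(R1)] It contains no heavy point and no bad pair.
\item[(R2)] $\sum_{a\in\cC}\Phi_{A,p}(z_a)=\int\Phi_{A,p}+O(n^{-2000}|A|)$ for all cells $A$ and all monomials $p$ of degree at most $800$.
\item[(R3)] $\sum_{a\in\cC}\Phi_{A\cap\cZ_{O'}}(z_a)\le|A\cap\cZ_{O'}|+n^{-2000}|A|$ for all $A$ and $O'$, and $\sum_{a\in\cC}\Phi_{W_i\cap\cZ_{\{i\}}}(z_a)\le CV\Delta$ for all $i$.
\end{itemize}
If $L_0$ is flat, then (F2) gives (R3) for every set without heavy points. It also gives the asymptotic formula in (R2) for the whole base with the heavy points and any $O(V_0)$ other points removed.

Put $X_{a,i}=\langle G_i,u_a\rangle$ for $i\notin O$. For $i\in O$, let the $X_{a,i}$ be new independent standard Gaussians. Write $X_a=(X_{a,i})_{i\in I_a}$. We call $a$ \emph{visible} if $X_a$ lies in the cube $[-T^2,T^2]^{I_a}$ and
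$$z_a+\sigma\sum_{i\in I_a}X_{a,i}f_i\in W.$$
This means $X_a\in E_a$, where $E_a$ is a union of at most two boxes. Let $E_{a,A}$ be the part of $E_a$ that corresponds to the cell $A$. Displacements of size at most $\Delta$ in the rows outside $I_a$ affect neither membership in $W$ nor the cell. So (R1) and (R3) give
\begin{equation}\label{mass}
\gamma(E_a)\le Ce^{-T/10},\qquad\sum_{a:\,i\in I_a}\gamma({\rm pr}_iE_a)\le CV\Delta,
\end{equation}
where ${\rm pr}_i$ forgets the coordinate $i$.

The \emph{load} of a set $S$ on the row $i$ is the number of $a\in S$ with $i\in I_a$. Put $m=T^{20}$. For $\nn=(n_A)$ with $\sum n_A\le M$, let $\Omega(\nn)$ be the event that the visible points of $\cC$ have the counts $n_A$ in the cells and have load at most $m$ on every row outside $O$. Let $\cN_{O'}$ be the number of visible $a$ with $I_a\cap O'\ne\emptyset$. For the Poisson process on $W$, write $\pi(\nn)$ for the probability of the counts $\nn$, and put
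$$\pi_{O'}(\nn)=\EE\bigl[5^{\cN(W\cap\cZ_{O'})};\text{ the counts are }\nn\bigr].$$

\begin{Prop}\label{sieve}
If $\cC$ is regular, then
\begin{align}
\EE[2^{\cN_O};\Omega(\nn)]&\le(1+o(1))\,\pi_O(\nn),\label{upper}\\
\PP(\Omega(\nn))&\ge(1-o(1))\,\pi(\nn)-2^{-m/2}\sum_i\pi_{\{i\}}(\nn).\label{lower}
\end{align}
If $O=\emptyset$, then for every row $i$,
\begin{equation}\label{tail}
\PP\{\Omega(\nn),\ |\langle G_i,u\rangle|>t|u|\}\le e^{-t^2/4}\pi(\nn)
\end{equation}
in each of two cases. In the first, $t\ge n^{1/4}$ and $u$ is arbitrary. In the second, $t\ge T^2/11$, $\bigl||u|-1\bigr|\le\eta$, and $|\langle u,u_b\rangle|\le\eta$ for all $b\in\cC$ except possibly one with $u_b=u$.
\end{Prop}

\begin{proof}
We write $\tilde O$ for a bound up to a power of $\log n$.

\smallskip\emph{Step 1. Empty boxes.} Let $S\subset\cC$ have loads at most $2m$ outside $O$, and condition on values $X_S=x_S$ in the cubes. In each row the covariance matrix of $S$ has the form $I+O(\eta)$ entrywise, and $m\eta=o(1)$. Hence the regression coefficients of the other variables on $X_S$ are $O(\eta)$, and their conditional covariances are at most $2\eta$. On its cube, the conditional density of each $X_b$ is $1+o(1)$ times that of $\gamma$. The rows remain independent. In this step all probabilities are conditional.

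For $t\in[0,\infty)^\nu$, let $E_b^t$ be obtained by shrinking the boxes of $E_b$ by $t_i$ at both ends in each row $i$. For $B\subset\cC\setminus S$, let $\mathcal V_B(t)$ be the event that $X_b\notin E_b^t$ for all $b\in B$, and let $Q_B(t)$ be its probability. We claim that, for $t'\ge t$ and $a\notin B\cup S$,
\begin{gather}
Q_B(t')\le e^{CV\Delta|t'-t|_1}Q_B(t),\label{l1}\\
\PP(\mathcal V_B(t)\mid X_a=x)\le2Q_B(t)\quad\text{for $x$ in the cube}.\label{l2}
\end{gather}
The proof is by induction on $|B|$, as for the Lov\'asz local lemma \cite{EL}.

First, \eqref{l1} implies \eqref{l2} for the same $B$. Replacing $x$ by another point $x'$ of the cube shifts the other variables only in the rows of $I_a$, by at most $3\eta(|x_i|+T^2)$ in the row $i$. So $\PP(\mathcal V_B(t)\mid x)\le\PP(\mathcal V_B(t')\mid x')$, with $t'-t$ given by these bounds. Average over $x'$ and apply \eqref{l1}. For arbitrary $x$, the same argument gives the bound $2e^{|x|_\infty}Q_B(t)$.

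Next assume \eqref{l2} for smaller sets. For $b\in B$ it gives
\begin{equation}\label{l3}
Q_B(t)\ge(1-3\gamma(E_b))\,Q_{B\setminus b}(t).
\end{equation}
If $t'=t+\delta e_i$, it follows from this and \eqref{mass} that
$$Q_B(t')-Q_B(t)\le\sum_{b\in B}2\,\PP\{X_b\in E_b^t\setminus E_b^{t'}\}\,Q_{B\setminus b}(t')\le C\delta V\Delta\,Q_B(t').$$
Taking small steps $\delta$ proves \eqref{l1}.

\smallskip\emph{Step 2. Smoothness.} Let $\Psi_S(x_S)$ be the density, with respect to $\gamma$, of the measure $\PP\{X_S\in dx_S,\text{ no point of }\cC\setminus S\text{ is visible}\}$. By \eqref{l2} and \eqref{l3},
\begin{equation}\label{insert}
\Psi_{S\cup a}\le4\Psi_S\quad\text{on the cubes}.
\end{equation}
For $a\in S$ and $i\in I_a$, differentiation in $x_{a,i}$ gives
\begin{equation}\label{deriv}
\partial_{a,i}\Psi_S=\lambda\Psi_S+\sum_{b\notin S,\ i\in I_b}\rho_b\int_{\partial E_b}\mathfrak n_i\,\Psi_{S\cup b}\,d\gamma.
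\end{equation}
Here $\lambda$ is the logarithmic derivative of the density of $X_S$ relative to $\gamma$. It is a linear form in at most $2m$ variables with coefficients $O(\eta)$. The number $\rho_b=O(\eta)$ is a regression coefficient, $\mathfrak n$ is the outer normal, and the integral is taken with the Gaussian surface measure. (To justify the differentiation, add a small independent Gaussian to every variable. The bounds are uniform, so the approximation obtained below survives when this noise tends to zero.)

The surfaces in \eqref{deriv} do not depend on $x_a$, and by \eqref{mass} the integrals of $|\mathfrak n_i|$ over them sum to $O(V\Delta)$. So \eqref{deriv} may be differentiated again. For $S$ with loads at most $m+1$, induction and \eqref{insert} give
$$|\partial_{x_a}^\beta\Psi_S|\le\tilde O(\eta^{|\beta|/2})\,\Psi_S,\qquad|\beta|\le401.$$

Write $P(\nn)=\PP(\Omega(\nn))$. Let $\Omega_a$ be the event $\Omega(\nn)$ for the set $\cC\setminus a$, and define $\psi_a$ by $\PP\{\Omega_a,X_a\in dx\}=\psi_a(x)\,d\gamma(x)$. This function is a sum over $S$ of integrals of $\Psi_{S\cup a}$, and the corresponding sum for $\Psi_S$ is at most $P(\nn)$. So on the cube, $\psi_a\le4P(\nn)$, and by Taylor's formula $\psi_a$ is within $n^{-20}P(\nn)$ of a polynomial of degree $400$. By Step 1, the part of $\psi_a\,d\gamma$ outside the cube has Gaussian tails and mass at most $e^{-T^4/3}P(\nn)$. We can thus read off the polynomial from the Hermite coefficients of $\psi_a$. On the cube,
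\begin{equation}\label{herm}
\psi_a(x)=\sum_{|\beta|\le400}\EE[\He_\beta(X_a);\Omega_a]\,\frac{\He_\beta(x)}{\beta!}+O(n^{-19}P(\nn)),
\end{equation}
where $\He_\beta$ are the Hermite polynomials in the variables $x_i$, $i\in I_a$.

\smallskip\emph{Step 3. Adding one point.} Put $\bar P(\nn)=P(0)\prod|A|^{n_A}/n_A!$. By \eqref{l3}, $P(0)\ge e^{-CV}$, and so $\bar P(\nn)\ge e^{-n^2}$. We show by induction on $\sum n_A$ that $P(\nn)\le(1+n^{-10})\bar P(\nn)$.

The events $\Omega_a$ and $\Omega(\nn)$ differ only when $a$ is visible. By \eqref{insert} and the inductive hypothesis, their symmetric difference has probability at most
$$C\gamma(E_a)(M/\mu)\bar P(\nn)\le e^{-T/11}\bar P(\nn).$$
The coefficient in \eqref{herm} is zero if $\beta$ involves a row of $O$. Otherwise we may now replace it by $B_\beta(u_a)$, where
$$B_\beta(u)=\EE\bigl[\He_\beta\bigl((\langle G_i,u\rangle)_i\bigr);\Omega(\nn)\bigr].$$
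This is a polynomial in $u$ of degree at most $400$ which \emph{does not depend on} $a$. Its coefficients are $O(n^{800}\bar P(\nn))$, since $\max|G_{il}|>n^2$ has probability below $e^{-n^3}$.

Integrate \eqref{herm} over $E_{a,A}$ and sum over $a$. Up to an error $e^{-T^4/4}$ for each $a$, the integral of $\He_\beta$ equals $\Phi_{A,\He_\beta}(z_a)$, and the latter vanishes if $\beta$ involves a row outside $I_a$. So we may sum over all $\beta$ supported outside $O$ and apply (R2). Translation along the $f_i$ does not change $u$, hence
$$\int\Phi_{A,\,u^\alpha\He_\beta}=\int_Au^\alpha\,dz\cdot\int_{[-T^2,T^2]^\nu}\He_\beta\,d\gamma.$$
The last factor is $O(e^{-T^4/3})$ unless $\beta=0$. We obtain
\begin{equation}\label{mecke}
\sum_a\PP\{\Omega_a,\ X_a\in E_{a,A}\}=|A|\bigl(P(\nn)+O(n^{-18}\bar P(\nn))\bigr).
\end{equation}
The left side is at least $(n_A+1)P(\nn+e_A)$. So adding a point increases $P/\bar P$ by at most $O(n^{-18})$, which completes the induction.

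\smallskip\emph{Step 4. Loads and normalization.} Write $2^{\cN_{O'}}$ as the number of subsets of the $\cN_{O'}$ points, and remove the points of a subset by \eqref{insert}. Using (R3), we get
\begin{equation}\label{load}
\EE[2^{\cN_{O'}};\Omega(\nn)]\le(1+o(1))\bar P(\nn)\prod_A\Bigl(1+\frac{4|A\cap\cZ_{O'}|}{|A|}\Bigr)^{n_A}.
\end{equation}
The product equals $\pi_{O'}(\nn)/\pi(\nn)$ and increases with $\nn$.

The left side of \eqref{mecke} exceeds $(n_A+1)P(\nn+e_A)$ only through configurations in which some row already has load $m$. By \eqref{insert} and \eqref{load}, the excess is at most $C|A|2^{-m}\bar P(\nn)\sum_i\pi_{\{i\}}(\nn)/\pi(\nn)$. Adding the points one at a time gives
$$\frac{P(\nn)}{\bar P(\nn)}\ge1-n^{-10}-CM2^{-m}\sum_i\frac{\pi_{\{i\}}(\nn)}{\pi(\nn)}.$$
A given row outside $O$ has load above $m$ with probability at most $(CV\Delta)^m/m!$. More than $M$ points are visible with probability $O(V/M)$. Hence $\sum_\nn P(\nn)=1-o(1)$. Also $\sum_\nn\pi_{\{i\}}(\nn)\le e^{CV\Delta}$. Summing our two bounds for $P(\nn)$ gives $P(0)=(1+o(1))e^{-|W|}$, that is, $\bar P(\nn)=(1+o(1))\pi(\nn)$. This proves \eqref{upper} and \eqref{lower}.

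\smallskip\emph{Step 5. Tails.} If $u=u_b$ in the second case, first remove $b$ from $\cC$. As in Step 3, this costs a factor $CM/\mu$. Condition on $X_S$, where $S$ is the visible set, and write $\langle G_i,u\rangle/|u|=m_0+\varsigma Y$ with $Y$ standard Gaussian and $\varsigma\le1$. In the first case $|m_0|\le CmT^2$, and fixing $Y$ shifts the variables of the row $i$ by at most $2|Y|$. In the second case $m_0=o(1)$, and the shift is $O(\eta|Y|)$. By \eqref{l1}, requiring that no other point be visible multiplies the density of $Y$ by at most $Ce^{CV\Delta(|Y|+1)}$ in the first case, and by at most $Ce^{|Y|}$ in the second. This gives \eqref{tail}.
\end{proof}

\subsection{Exceptional points}

Let $\cR$ be the set of non-ordinary points with $|u(z)|\le2\sqrt n$ that lie in $K(c+3\Delta(2+|u(z)|)\one)$ for some center $c$. A uniform point of $K(y)$ has the form $-y+(n+\Sigma y)E/\Sigma E$, where the $E_l$ are independent exponential variables. For the simplices in question, this representation gives the following standard bounds.
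\begin{itemize}
\item We have $|u|>U\ge2$ with probability at most $e^{-\kappa U\sqrt n}$.
\item In $K(c+12\Delta\one)$, the first two conditions for an ordinary point fail with probability at most $e^{-n^{1/3}}$, and the third with probability at most $e^{-T^4}$.
\item For fixed $u'$ with $|u'|\le2$, we have $|\langle u',u\rangle|>\eta$ with probability at most $e^{-\kappa\eta\sqrt n}$.
\end{itemize}
Since $|K(c+CU\Delta\one)|\le e^{O(UT^3)}$, a dyadic decomposition in $|u|$ shows that $|\cR|\le e^{-T}$. The set of bad pairs has measure at most $e^{-n^{0.35}}$.

Write the base as $\Lambda_0^j=L_0+\one+t_0^j$, and give the point $x+\one+t_0^j$ the label $(x,e_j)\in L_0\oplus\Z^k$. The vector $\zeta$ is a linear function of the label. Points are \emph{independent} if their labels are linearly independent.

Fix $q<d$ and $\mathbf e_1,\dots,\mathbf e_q\in\Z^k$. For a nonnegative function $\varphi$ on $H_0^q$,
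\begin{equation}\label{siegel}
\EE\sum\varphi(x_1+\mathbf e_1\cdot t_0,\dots,x_q+\mathbf e_q\cdot t_0)=\int\varphi,
\end{equation}
where the sum is over $x_i\in L_0$ with the $(x_i,\mathbf e_i)$ linearly independent. Indeed, after a substitution from ${\rm GL}_q(\Z)$, the nonzero $\mathbf e_i$ are independent and give independent uniform shifts. The remaining variables are covered by the Siegel--Rogers formula for independent lattice vectors \cite{R0}.

\begin{Le}\label{dep}
Let $q\le n/T$ and $\max(1,|B|)^q\le e^{n/100}$. The probability that $B$ contains a dependent set of at most $q$ base points is at most $e^{-n/10}$.
\end{Le}

\begin{proof}
A minimal dependent set has $j\ge3$ points, and it satisfies a primitive integer relation with nonzero coefficients $c_1,\dots,c_j$. Apply \eqref{siegel} to a basis of $\Z^j/\Z c$. For a given relation and a given choice of cosets, the expected number of such sets is at most $|c|_\infty^{-d}|B|^{j-1}$. If $|c|_\infty=1$, the sharp Young inequality \cite{B},
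$$\|f_1*f_2*f_3\|_\infty\le(\sqrt3/2)^d\prod\|f_i\|_{3/2},$$
improves this to $(\sqrt3/2)^d|B|^{j-1}$. Now sum over $j$, $c$ and the $k^j$ choices of cosets.
\end{proof}

We record what admissibility gives. Suppose that (ii) of Proposition~\ref{void} holds. The admissible points $y$ there have $|y|_1\le6D$, so $X(z+y)=X(z)+o(1)$. Consequently:
\begin{itemize}
\item[($*$)] Every candidate has $|X(z_a)|_\infty\le T^2$. The preimage under $g$ of every point of $\Lambda^j\cap K(c+3\Delta\one)$ is a candidate or lies in $\cR$.
\end{itemize}
Moreover, the bound on $G$ implies that $g$ changes $\ell_1$-distances by a factor $1+o(1)$.

\begin{proof}[Proof of Proposition~\ref{void}]
Take $O=\emptyset$, $\chi=0$, and the sets $W^j$ as cells. On $\mathcal S$, the lattice $L_0$ is flat and the base satisfies (iii) with $D/3$ in place of $D/2$. We show that, outside a set of probability $e^{-n\log^2n}$, every such base contains a regular set. By ($*$), none of its points is visible if the $W^j$ are empty. The proposition then follows from \eqref{upper} with $\nn=0$.

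Choose a maximal family of disjoint bad pairs whose points are jointly independent. Let $\mathcal L_1$ be the span of their vectors $\zeta$. Let $\mathcal L_2$ be the span of the vectors $\zeta$ of the base points in $\cR$. By \eqref{siegel}, outside a set of probability $e^{-n\log^2n}$,
$$\dim\mathcal L_1\le2n^{0.7},\qquad\dim\mathcal L_2\le n\log^3n/T.$$
For any subspace $\mathcal L$, the function $|{\rm pr}_{\mathcal L}\zeta|^R$ is a polynomial of degree $R$. So (F2) and Borell's moment inequality for log-concave measures \cite{Bo} give
$$\sum_{z\text{ not heavy}}\Phi_{K(c)}(z)\,|{\rm pr}_{\mathcal L}\zeta(z)|^R\le CV\Bigl(CR\sqrt{\frac{\dim\mathcal L+D^2}n}\Bigr)^R+e^{-\log^4n}.$$
Remove the heavy points, the points with $|{\rm pr}_{\mathcal L_1}\zeta|>\eta$, and the points with $|{\rm pr}_{\mathcal L_2}\zeta|\ge1/4$. By the last inequality, the non-heavy ones among them have a total of $\Phi_W$ smaller than any power of $n$. Remove also the points with $|\zeta|<1/4$, of which each coset has at most one. All remaining points of the sets $K^+(c)$ are candidates.

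For $i\ne j$, the set $\Lambda_0^i-\Lambda_0^j$ contains at most one vector $v_{ij}$ shorter than $\sqrt n/4$. By the separation (iii), the simplices $K^+(c)\cap(K^+(c')+v_{ij})$ have volume less than $1$. Remove the points of $\Lambda_0^i$ in them. By (F1) there are $O(V_0)$ such points.

The remaining candidates satisfy (R2) and (R3). Suppose that two of them, $a$ and $b$, form a bad pair. By maximality, a nontrivial combination of $\zeta_a$ and $\zeta_b$ lies in $\mathcal L_1$. Both vectors have length $1+O(\eta)$ and are within $\eta$ of $\mathcal L_1^\perp$. Hence $|\zeta_a\mp\zeta_b|=O(\eta)$ for one of the two signs. If $|\zeta_a-\zeta_b|=O(\eta)$, then $z_a-z_b$ is some $v_{ij}$, and $a$ has been removed. The case $|\zeta_a+\zeta_b|=O(\eta)$ is impossible, because $z_a$ has $n/100$ coordinates above $3$, while $z_b$ has only $O(D)$ coordinates below $-1/2$. So (R1) holds as well.
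\end{proof}

\subsection{Proof of Proposition~\ref{peaks}}

The probability in question depends on $y^j$ only through its height. Let $Y_h$ be the set of $y\in\Gamma$ of height $h$ with $y_0\le y\le y_0+w\one$. It contains at most one top, because any two of its points differ by a competitor. Dropping the upper restriction changes its size by a factor $1+o(1)$, so $\#Y_h=n^{3n}e^{n+o(n)}$. By Theorem~\ref{poisson},
\begin{equation}\label{theta}
\Theta:=\prod_j\#Y_{h^j}\,\tau(h^j)=e^{k(n-V)+o(n)}=e^{-k|K(y_0)|+o(n)}.
\end{equation}
It suffices to show that $L_0$ is flat and that separated peaks $y^j\in Y_{h^j}$ exist with probability $(1+o(1))\Theta$.

For $v\in w\Z^n$ with $|v|_1\le\ell$, let $\cA_v$ be the following event. The lattice $L_0$ is flat. There are admissible tops $y^j\in Y_{h^j}$ of $\Lambda^j$, separated as in the proposition. Finally, $\Lambda^1$ has an admissible hole $y^1+s$ with $s$ as in (T3); for $v=0$ this is automatic. We first prove that
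\begin{equation}\label{Av}
\PP(\cA_v)\le\bigl((1+o(1))\,\omega(v)+e^{-n/100}\bigr)\Theta.
\end{equation}

\smallskip\emph{Cells.} Take the centers $0,v$ for $j=1$, and the center $0$ for $j>1$. For each $O$ take the window \eqref{zone}. For each $b\in\{2\Delta e_O,-2\Delta e_O,v-2\Delta e_O\}$, classify the points of the window as follows. Record whether the point lies in $K(b+2w\one)$. If it does, list its coordinates with $z_l+b_l\le2w$, together with their intervals of length $\varepsilon$.

The classes of volume at least $\mu$ in which every list has at most $\log^2n$ entries are cells. The rest of the window forms one more cell for each $j$. Let $A_*$ be the union of these last cells. There are $e^{O(\log^3n)}$ classes with short lists, and the points with a long list have total volume at most $CV(C/\log^2n)^{\log^2n}$. Hence $|A_*|\le e^{-\log^2n}$. All cells have the required properties, by inclusion--exclusion. For $y\in Y_h$ and a configuration avoiding $A_*$, the event $\cT(y,v,O,J)$ is determined by the cell counts.

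\smallskip\emph{Exceptional points.} Fix $O$. Let $q_1$ be the number of base points that are heavy or lie in $\cR$. These points lie in a fixed set of volume at most $e^{-T/30}$. Let $q_2$ be the size of a maximal family of disjoint bad pairs, and put $q=q_1+2q_2$. Let $\cB_O$ be the event that one of the following occurs:
\begin{itemize}
\item $q_1\ge n/2T$ or $q_2\ge n^{0.7}$;
\item there is a dependent set of at most $n/T$ points among the $q_1$ points;
\item there is a dependent set of at most $3n^{0.7}$ candidates.
\end{itemize}
By \eqref{siegel} and Lemma~\ref{dep},
$$\PP(\cB_O)\le e^{-n/70},\qquad\PP\{q=i,\ \cB_O\text{ fails}\}\le e^{-Ti/100}.$$
There are $e^{o(n)}$ sets $O$. On $\cA_v$ the point $y_0$ is a hole of every $\Lambda^j$. So Proposition~\ref{void} and \eqref{theta} show that the union of the $\cB_O$ contributes at most $e^{-n/100}\Theta$ to $\PP(\cA_v)$. Outside this union, removing the $q$ exceptional points leaves a regular set $\cC_O$ of candidates.

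\smallskip\emph{The choice of $O$.} Draw the auxiliary Gaussians for all candidates and all rows. They are all at most $T^2$ in absolute value with conditional probability $1-o(1)$, and we assume this. By ($*$), the position of a candidate in the model with the set $O$ then differs from its true position $g(z_a)$ by at most $2\Delta e_O$, coordinatewise. A visible candidate stays visible when $O$ grows, because the window grows by the same amount.

Start with $S=O=\emptyset$. As long as $|S|<M$ and some visible candidate is not in $S$, add it to $S$, and let $O$ be the set of rows on which $S$ has load at least $m$. At the end, $|O|\le MT^4/m\le n/T^{15}$. Also, at least $m|O|/T^4=T^{16}|O|$ points of $S$ have $I_a\cap O\neq\emptyset$.

If $|S|=M$, then $M/2$ points of $\cC_O$ are visible and have loads at most $m$ outside $O$. By the density bound in Step 1, this has probability at most $(CV/M)^{M/2}$ for each $O$. The total is at most $e^{-M}$, which is negligible.

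Otherwise $S$ is the set of all visible candidates. Then $\Omega(\nn)$ holds for $\cC_O$ with some $\nn$, and $\cN_O\ge T^{16}|O|-q$. Let $q'$ be the number of visible points of $\cC_O$ in $A_*$. By ($*$), at most $q+q'$ true points of the simplices $K(2w\one)$ fail to correspond to visible points of $\cC_O$ outside $A_*$. Such a point $z\in\Lambda^j$ has a coordinate $l$ with $z_l+y_l^j\le0$. Put this $l$ into a set $J_j$. Then $z\notin K(y^j+s)$ whenever $s$ is nonpositive on $J_j$.

It follows that the visible points of $\cC_O$ outside $A_*$ satisfy $\cT(y^1,v,O,J_1)$, and $\cT(y^j,0,O,J_j)$ for $j>1$. Indeed, (T1) and (T3) follow from the bound $2\Delta e_O$ on the change of position. For (T2), take a true point of $K(y^j+s)\setminus K(y^j)$. It has $z_l+y_l^j>0$ for all $l\in O$, and $z_l+y_l^j\le0$ for some $l\notin O$. So its model position lies in the required set.

Now apply \eqref{upper} and Lemma~\ref{relax}. In the Poisson model, the $q'$ points of $A_*$ contribute a factor at most $(5|A_*|)^{q'}$. There are at most $(kn+1)^{q+q'}$ choices of the sets $J_j$. So the remaining part of $\PP(\cA_v)$ is at most
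$$(1+o(1))\,\omega(v)\,\Theta\sum_{O,q,q'}e^{-Tq/100}\,2^{q-T^{16}|O|}\,e^{kT^4|O|}\,n^{7(q+q')}e^{-q'\log^2n}.$$
The sum is $1+o(1)$. This proves \eqref{Av}, and the case $v=0$ is the required upper bound.

\smallskip\emph{The lower bound.} Take $v=0$ and $O=\emptyset$. For $t\ge T^2/11$, let $B_t$ be the set of $z$ with $|u(z)|\le2\sqrt n$ and
$$z\in K\bigl((21\Delta+\sigma\min(2t|u(z)|,4n^{3/4}))\one\bigr).$$
The tail bound for $|u|$ gives $|B_t|\le e^{CtT}$ for $t\le n^{0.4}$. For larger $t$ we have $|B_t|\le e^{5Tn^{3/4}}$. In both cases $|B_t|\le e^{t^2/10}$. By Lemma~\ref{flat} and first moments, the base has all the following properties with probability $1-o(1)$:
\begin{itemize}
\item $L_0$ is flat, and the cosets are at distance at least $\sqrt n/2$ from each other;
\item there are no heavy points and no points in $\cR$;
\item $B_t$ contains at most $e^{t^2/9}$ points for each $t=2^iT^2/11$;
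\item all points of $B_{n^{1/4}}$ have $\bigl||u|-1\bigr|\le\eta$, and their vectors $u$ have pairwise scalar products at most $\eta$ in absolute value.
\end{itemize}
For such a base, the set of all candidates is regular.

Sum \eqref{lower} over the counts $\nn$ that avoid $A_*$ and give a top in each $Y_{h^j}$. These counts have Poisson probability $(1-o(1))\Theta$. Indeed, the event $\cN(W)>M$ is negligible. Tops with $q'\ge1$ points in $A_*$ contribute at most $\Theta\sum_{q'\ge1}n^{7q'}|A_*|^{q'}$, by the argument with the sets $J_j$ above. A top satisfies $\cT(y,0,\{i\},\emptyset)$, so by Lemma~\ref{relax} the negative terms in \eqref{lower} total at most $n2^{-m/2}e^{kT^4}\Theta=o(\Theta)$.

By \eqref{tail}, at a cost $o(\Theta)$ we may require that $\max|G_{il}|\le n^{1/4}$, and that $|X(z)|_\infty\le t|u(z)|$ for all base points of $B_t$ and all $t=2^iT^2/11$. Consider a base point $z$ such that $z$ or $g(z)$ lies in $K(21\Delta\one)$. It has $|X(z)|_\infty\le4n^{3/4}$. If $|X(z)|_\infty/|u(z)|$ were in $(t,2t]$ for one of our values of $t$, then $z$ would lie in $B_t$, a contradiction. Hence $|X(z)|_\infty\le T^2|u(z)|/11$.

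So all points of the sets $Y_{h^j}$ are admissible, and by ($*$) the visible counts are the true counts. Thus, with probability at least $(1-o(1))\Theta$, the lattice $L_0$ is flat and there are admissible tops $y^j\in Y_{h^j}$ with ${\rm dist}(\Lambda^i+y^i,\Lambda^j+y^j)\ge\sqrt n/4$ for $i\ne j$.

It remains to discard the case in which one of them, say $y^1$, is not a peak. Then there is an admissible hole $y^1+s$ of height at most $h_+$, with $s\in\Gamma$, $s\succ0$ and $|s|_1\le2D$. If $|s|_1\le\ell$, then $[s]\ne0$, because $y^1$ is a top. There are $e^{o(n)}$ possible values of $[s]$, so by \eqref{Av} this case has probability $o(\Theta)$. If $|s|_1>\ell$, rounding $y^1+s$ down gives a hole $c\in\mathcal G$. Apply Proposition~\ref{void} with the centers $y_0,c$ for $j=1$ and the center $y_0$ for $j>1$. By \eqref{far} and \eqref{theta}, this case also has probability $o(\Theta)$. Proposition~\ref{peaks} is proved. \qed

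\section{Concluding remarks}

Marklof and Str\"ombergsson \cite{MS} showed that the normalized diameter of a random circulant digraph with $d$ generators has the same limit law as $f(a)$. So Theorem~\ref{main} also gives a Gumbel law for these diameters.

The constant $b_n$ is defined exactly through the Poisson model, but we have no closed formula for it with error $o(1)$. By Theorem~\ref{main}, it may be replaced by the $e^{-1}$-quantile of $\theta_n$. The limits in Theorem~\ref{main} are iterated, and we have not determined how fast $N$ must grow with $n$.

The proof uses the shape of the simplex in two places. Its coordinate description gives the sparse structure of the rows, and its asymmetry excludes the case $\zeta_b\approx-\zeta_a$ in Proposition~\ref{void}. For a symmetric body the holes occur in pairs $\pm y$, and the corresponding limit law for the Euclidean ball is not proved here.

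\end{document}
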